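# Acceleration Inside the Black Box: Running-Time Lower Bounds for Convex Minimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Accelerated methods are known to be optimal among algorithms that see the objective only through a first-order oracle. We ask whether they remain optimal when the algorithm receives the code of the oracle. We show that any $T$ search problems with unique solutions can be turned into a smooth convex function with two properties. Its gradient can be evaluated at every point by solving at most *one* of the problems, while any point more accurate than the black-box bound allows reveals the solutions to *all* of them.

This has two consequences. First, under cryptographic assumptions, the running-time exponent of accelerated gradient descent can be improved if and only if the iteration of an arbitrary Boolean circuit can be sped up by the same exponent. The equivalence also holds for Hölder-smooth, Lipschitz, and strongly convex objectives. Second, for programs that call an ideal hash function, the exact black-box minimax bound for smooth minimization holds for all algorithms, including its leading constant.

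## 1 Introduction

First-order methods are usually compared by counting gradient evaluations. Suppose that $f$ is convex, has a $1$-Lipschitz gradient, and has a minimizer in the unit ball. Nesterov's method [Nes83] reaches error $\epsilon$ after $O(1/\sqrt\epsilon)$ evaluations, and in high dimension no oracle algorithm does better [NY83]. Diakonikolas and Orecchia [DO18] attained the same rate by a different, predictor-corrector mechanism, and also treated Hölder-smooth and Lipschitz objectives. The oracle lower bounds are the reason all these methods are called optimal.

An actual algorithm, however, is handed a program. If one run of the program costs $S$, an accelerated method costs about $S/\sqrt\epsilon$. Oracle lower bounds do not show that this cost is necessary, since the algorithm may read the program, simplify it, or share work between runs. The textbook hard instance is a tridiagonal quadratic, which can be minimized in linear time by anyone who sees it. Smoothing [Nes05] is a well-known example of using visible structure to get past an oracle lower bound. It is therefore natural to ask whether some general use of the code is faster than acceleration.

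**Main Contributions.** We give tight evidence that it is not. Let $N$ be the black-box complexity of the problem. Under cryptographic assumptions, we prove that the following are equivalent for each $\beta\in[0,1]$ (Theorem 3.4):

- Smooth convex functions on $\mathbb R^d$ with gradient circuits of size $S$ can be minimized in time $S^{1+o(1)}N^\beta$, plus a polynomial in $d$, $N$ and the precision.
- The $T$-th iterate of *any* circuit of size $s$ on $n$ bits can be computed in time $s^{1+o(1)}T^\beta+\mathrm{poly}(n,T)$.

A polynomial improvement over acceleration would thus speed up iterative computation in general. In particular, it would give an exponential improvement over exhaustive search for circuit satisfiability (Corollary 3.5).

We also consider programs that call an ideal hash function, where no assumption is needed. An algorithm whose time is slightly less than that of $N+1$ gradient evaluations cannot improve, by any fixed factor, on the error of $N$ steps of the Optimized Gradient Method (Theorem 3.1). This holds even for parallel algorithms.

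**Other Technical Contributions.** Both results follow from an unconditional construction, given in Section 2. Hard oracle instances depend on $T$ hidden directions. A program that stores these directions gives them away, and a program that recomputes all of them is as expensive as solving the problem.

We let the *query point* store them. Each direction is a codeword for the solution of a search problem, and the program decodes and checks the directions that correlate with the query. The objective is designed so that at most one further direction affects the gradient. The function is exactly convex, and the guarantee holds at every point of $\mathbb R^d$.

The instances are artificial, and their dimension is a large polynomial in $N$. Our results concern general-purpose algorithms in the regime where evaluating the gradient dominates the cost. They do not restrict methods for structured classes such as linear programs.

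### 1.1 Related Work

The oracle complexity of the classes considered here is classical [NY83, NN85, Nes04, GN15]. For smooth functions, Drori [Dro17] proved the exact bound, which is attained by the Optimized Gradient Method [DT14, KF16]. Our objectives are perturbations of a dual form of Drori's function and of Nesterov's quadratic chain. Making such chains insensitive to small correlations is standard in lower bounds for parallel and randomized oracle algorithms [Nem94, WS16].

For functions given by circuits, hardness is known for *nonconvex* local optimization [HY17, FGHS21]. That literature embeds a path of verifiable states into a continuous problem [BPR15, HY17], sometimes through an error-correcting code [Rub16]. We borrow both ideas. Convex problems are solvable in polynomial time, so here the reduction must preserve the exponent as well as convexity. We are not aware of a published running-time lower bound matching acceleration for convex functions given as programs.

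Our search problems come from time-based cryptography. Basing hard puzzles on a worst-case assumption through randomized encodings is due to Bitansky et al. [BGJ+16]. Encodings of repeated circuits were studied in [AMZ24]. Hash chains and chains of garbled circuits are standard tools.

### 1.2 Preliminaries

All norms are Euclidean, and $f^*$ denotes the minimum of $f$.

**Definition 1.1.** Both classes below consist of differentiable convex functions $f:\mathbb R^d\to\mathbb R$ with a minimizer in the unit ball. To each we attach the order $N$ of its black-box complexity at error $\epsilon\le 1/2$.

- For rational $\nu\in[0,1]$, the class $\mathcal H_\nu$ requires $\|\nabla f(x)-\nabla f(y)\|\le\|x-y\|^\nu$. Here $N=\epsilon^{-2/(1+3\nu)}$.
- The class $\mathcal S_\kappa$ requires $f$ to be $1$-smooth and $(1/\kappa)$-strongly convex. Here $N=\sqrt\kappa\ln(1/\epsilon)$, and we always assume $\kappa\ge12$ and $\epsilon\le\kappa^{-4}$.

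The smooth class is $\mathcal H_1$. Functions in $\mathcal H_0$ are $1$-Lipschitz, so lower bounds for $\mathcal H_0$ apply to non-smooth minimization.

**Definition 1.2** (Puzzle System). A system of $T$ puzzles with $k$-bit solutions is a pair of procedures $\mathsf{Test}$ and $\mathsf{Solve}$ with the following properties for each $j\in\{1,\dots,T\}$. Exactly one string $u_j\in\{0,1\}^k$ passes $\mathsf{Test}(j,\cdot)$, and $\mathsf{Solve}(j,u_{j-1})=u_j$. We set $u_0=0^k$.

The reader should think of $\mathsf{Test}$ as cheap and $\mathsf{Solve}$ as expensive. We will use the following form of Sudan's list decoding [Sud97], proved in Appendix A.

**Proposition 1.3.** *For every $k$ and rational $\gamma\in(0,1)$, there are $m=\mathrm{poly}(k,1/\gamma)$ and explicit unit vectors $E(u)\in\mathbb R^m$, $u\in\{0,1\}^k$, with the following property. Given a rational $y\in\mathbb R^m$, all $u$ with $|\langle E(u),y\rangle|>\gamma\|y\|$ can be listed in deterministic polynomial time.*

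## 2 Convex Functions from Puzzles

This section is unconditional. Its goal is to establish the following property for each class.

**Definition 2.1.** A class *encodes $T$ puzzles at accuracy $\epsilon$* if there are deterministic algorithms $\mathsf{Eval}$ and $\mathsf{Extract}$ such that, for every system of $T$ puzzles, some $f$ in the class satisfies the two conditions below. The function $f$ depends only on $u_1,\dots,u_T$.

> **Evaluation.** Given any rational $x$ and an integer $p$, $\mathsf{Eval}$ returns $f(x)$ and $\nabla f(x)$ to within $2^{-p}$. It calls $\mathsf{Solve}$ at most once.
>
> **Extraction.** Given any rational $x$ with $f(x)-f^*\le\epsilon$, $\mathsf{Extract}$ returns $u_1,\dots,u_T$. It never calls $\mathsf{Solve}$.

The dimension and the number of calls to $\mathsf{Test}$ must be polynomial in $T$ and $k$. All remaining work must be polynomial in $T$, $k$, $p$ and the bit length of $x$. When a statement involves $1/\delta$ or $\kappa$, we allow polynomial dependence on that parameter too.

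### 2.1 Visible and Hidden Blocks

Write $x=(x_1,\dots,x_T)$ with $x_j\in\mathbb R^m$, and let $v_j=E(u_j)$. Call block $j$ *visible* at $x$ if
$$|\langle v_j,x_j\rangle|>\gamma\|x_j\|,$$
and *hidden* otherwise. This notion is invariant under scaling $x$, so we are free to rescale the objectives below.

**Lemma 2.2.** *Using only $\mathsf{Test}$, one can determine in polynomial time which blocks are visible at $x$, and recover $u_j$ for each visible block.*

*Proof.* Apply Proposition 1.3 to $x_j$ and test each listed string. By uniqueness, a string passes exactly when $u_j$ is in the list, which is exactly when the block is visible. ∎

### 2.2 The Chain Objective

Fix $c_1,\dots,c_T>0$ and $\xi\in(0,1]$, and define
$$b_j=1-\frac{c_T^2}{2}+\sum_{i\ge j}c_i^2,\qquad R^2=\sum_{j=1}^T\frac{b_j^2}{c_j^2}.$$
Then $b_j-b_{j+1}=c_j^2$ for $j<T$, and $b_j-c_j^2/2\ge1$ for all $j$. Choose rationals $\zeta,\gamma\in(0,1)$ with
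$$\zeta\le\xi\min\left\{\frac{c_{\min}}{T^{3/2}},\ \frac1{T(1+2R)}\right\},\qquad \gamma\le\frac{\zeta}{2c_{\max}}.\tag{2.1}$$
With $\rho(x)=\sqrt{1+\|x\|^2}$, let
$$\ell_j(x)=b_j-c_j\langle v_j,x_j\rangle+(T+1-j)\,\zeta\rho(x),$$
$$f(x)=\max_{\alpha\ge0,\ \sum_j\alpha_j\le1}\ \sum_{j=1}^T\Big(\alpha_j\ell_j(x)-\frac{c_j^2\alpha_j^2}{2}\Big).\tag{2.2}$$

The terms involving $\rho$ give earlier blocks a small advantage that grows with $\|x\|$. We first check that they have little effect on the parameters of $f$.

**Lemma 2.3.** *The function $f$ is convex and $(1+\xi)^3$-smooth, and $\|\nabla f\|\le(1+\xi)c_{\max}$ everywhere. Its minimum is $0$, attained at a point of norm $(1+\xi)R$.*

*Proof.* Convexity holds because each $\ell_j$ is convex and $\alpha\ge0$.

Let $B$ be the set of vectors $(c_j\alpha_j)_j$ with $\alpha$ feasible in (2.2), and let $\Pi$ be the projection onto $B$. With $\Phi(x)=(\ell_j(x)/c_j)_j$,
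$$f(x)=\max_{a\in B}\Big\{\langle a,\Phi(x)\rangle-\tfrac12\|a\|^2\Big\},\qquad \nabla f(x)=\Phi'(x)^{\top}\,\Pi(\Phi(x)).$$
The Jacobian is $\Phi'(x)=-V+h\nabla\rho(x)^\top$, where $V$ has orthonormal rows and $h_j=(T+1-j)\zeta/c_j$. By (2.1), $\|h\|\le\xi$, and $0\le\langle h,a\rangle\le T\zeta\le\xi$ for all $a\in B$.

Since $\|\nabla\rho\|\le1$, we have $\|\Phi'\|\le1+\xi$. Vectors in $B$ have norm at most $c_{\max}$, which gives the bound on $\|\nabla f\|$. Both $\Pi$ and $\nabla\rho$ are $1$-Lipschitz, so
$$\|\nabla f(x)-\nabla f(y)\|\le\big((1+\xi)^2+\xi\big)\|x-y\|\le(1+\xi)^3\|x-y\|.$$

Taking $\alpha=0$ shows that $f\ge0$. Let $x^*_j=(1+\xi)(b_j/c_j)v_j$. Then $\|x^*\|=(1+\xi)R$, and
$$\ell_j(x^*)\le-\xi b_j+T\zeta(1+2R)\le0\quad\text{for all }j.$$
Hence $f(x^*)=0$. ∎

The next lemma is the key step. It makes no assumption about how $x$ was produced.

**Lemma 2.4.** *Suppose that block $j$ is hidden at $x$. Then $f(x)>1$. Moreover, the maximizer in (2.2) has $\alpha_i=0$ for every hidden block $i>j$.*

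*Proof.* By (2.1), every hidden block $i$ satisfies $|c_i\langle v_i,x_i\rangle|<\zeta\rho(x)/2$. In particular $\ell_j(x)>b_j$, and taking $\alpha=e_j$ gives $f(x)>b_j-c_j^2/2\ge1$.

If $i>j$ is also hidden, then
$$\ell_j(x)-\ell_i(x)>b_j-b_i+(i-j-1)\zeta\rho(x)\ge c_j^2.$$
Suppose that $\alpha_i>0$. Moving mass from $\alpha_i$ to $\alpha_j$ preserves feasibility and changes the objective at rate
$$\ell_j(x)-\ell_i(x)-c_j^2\alpha_j+c_i^2\alpha_i>0.$$
This contradicts optimality. ∎

**Lemma 2.5.** *Suppose that the $c_j$ are efficiently computable, and that $c_j$, $1/c_j$ and $1/\xi$ are polynomially bounded. Then $f$ has the evaluation and extraction properties at accuracy $1$.*

*Proof.* We can satisfy (2.1) with $1/\gamma$ polynomially bounded.

$\mathsf{Eval}$ first applies Lemma 2.2. If some block is hidden, let $j$ be the first one. Then $u_{j-1}$ is known, and one call to $\mathsf{Solve}$ gives $u_j$. By Lemma 2.4, the maximizer in (2.2) is supported on the visible blocks together with $j$, and $\ell_i$ is now known for each of these indices.

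On these indices, $\alpha_i=(\ell_i(x)-t)_+/c_i^2$, where $t\ge0$ is the smallest number for which $\sum_i\alpha_i\le1$. This determines $f(x)$ and $\nabla f(x)=\sum_i\alpha_i\nabla\ell_i(x)$. Bisection on $t$ gives $p$ bits of accuracy in polynomial time.

If $f(x)\le1$, then all blocks are visible by Lemma 2.4, so $\mathsf{Extract}$ only needs to apply Lemma 2.2. ∎

### 2.3 Smooth Minimization

For an integer $N\ge1$, let
$$\theta_0=1,\qquad\theta_i=\frac{1+\sqrt{1+4\theta_{i-1}^2}}2\quad(0<i<N),\qquad\theta_N=\frac{1+\sqrt{1+8\theta_{N-1}^2}}2.$$
In high dimension, the minimax error on $\mathcal H_1$ after $N$ oracle calls is exactly $1/(2\theta_N^2)\sim1/N^2$ [KF16, Dro17].

**Theorem 2.6.** *For every $\delta\in(0,1)$, the class $\mathcal H_1$ encodes $N+1$ puzzles at accuracy $(1-\delta)/(2\theta_N^2)$.*

*Proof.* Let $T=N+1$ and $\sigma_j=2\theta_{j-1}-1$. Then
$$\sigma_1=1,\qquad \sigma_j^2-1=(1+\sigma_{j-1})^2\quad(1<j<T),\qquad \sigma_T^2-1=2(1+\sigma_{T-1})^2.$$
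Set $c_T^2=2/\sigma_T$ and, going backwards, $c_j^2=b_{j+1}/\sigma_j$. Thus $b_T=1+1/\sigma_T$ and $b_j=(1+1/\sigma_j)b_{j+1}$. The recursion gives $j\le\sigma_j\le3j$. Hence $b_j\le T+1$ and $1/(3T)\le c_j^2\le T+1$, so Lemma 2.5 applies.

By induction on $j<T$,
$$\sum_{i\le j}\frac{b_i^2}{c_i^2}=(\sigma_j^2-1)b_j+\frac{\sigma_jb_j^2}{b_{j+1}}=(1+\sigma_j)^2\,b_{j+1}.$$
Adding the last term gives
$$R^2=\frac{\sigma_T^2-1}{2}\,b_T+\frac{\sigma_T}{2}\,b_T^2=\frac{(1+\sigma_T)^2}{2}=2\theta_N^2.$$

Take $\xi=\delta/5$. By Lemma 2.3, the function
$$x\mapsto \frac{f\big((1+\xi)Rx\big)}{(1+\xi)^5R^2}$$
belongs to $\mathcal H_1$. Accuracy $1$ for $f$ becomes accuracy $(1+\xi)^{-5}R^{-2}\ge(1-\delta)/(2\theta_N^2)$. ∎

### 2.4 Hölder-Smooth and Lipschitz Objectives

A different choice of weights handles all smoothness exponents together.

**Theorem 2.7.** *The class $\mathcal H_\nu$ encodes $T$ puzzles at accuracy $T^{-(1+3\nu)/2}/128$.*

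*Proof.* Take $c_j=T^{-1/2}$ and $\xi=1$. Then $b_j\le2$ and $R\le2T$. Let $M=128\,T^{(1+3\nu)/2}$ and $g(x)=f(4Tx)/M$. By Lemma 2.3, $g$ has a minimizer in the unit ball, and
$$\|\nabla g(x)-\nabla g(y)\|\le\frac{128\,T}{M}\min\big\{T\|x-y\|,\ T^{-1/2}\big\}\le\|x-y\|^\nu.$$
The last step uses $\min\{a,a'\}\le a^\nu (a')^{1-\nu}$. Lemma 2.5 gives the claim at accuracy $1/M$. ∎

### 2.5 Strongly Convex Minimization

To capture the factor $\ln(1/\epsilon)$, we need $1/\gamma$ to stay polynomial when $\epsilon$ is exponentially small. We therefore use a chain whose links are homogeneous.

**Theorem 2.8.** *The class $\mathcal S_\kappa$ encodes $T$ puzzles at accuracy $\epsilon$ whenever $36T\le\sqrt\kappa\ln(1/\epsilon)$.*

*Proof.* Let $\zeta=1/\kappa$, $\gamma=\zeta/2$ and $\mu=12/\kappa\le1$. We now use messages of length $kT$, and let $v_j=E(u_1\cdots u_j0\cdots0)$ encode a whole prefix. A candidate prefix can be tested piece by piece, so Lemma 2.2 recovers $u_1,\dots,u_j$ from any visible block $j$.

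Fix a constant block $x_0=v_0=E(0\cdots0)$, write $z_j=\langle v_j,x_j\rangle$, and define
$$t_j=\Big(|z_{j-1}-z_j|-\zeta\,\|(x_{j-1},x_j)\|\Big)_+,\qquad f(x)=\frac12\sum_{j=1}^Tt_j^2+\frac\mu2\|x\|^2.$$

*Curvature.* Each link has the form $\varphi(y)=\frac12t(y)^2$, where $t(y)=(|\langle a,y\rangle|-\zeta\|y\|)_+$ and $\|a\|=\sqrt2$. The function $\varphi$ is continuously differentiable. Where $t>0$, its Hessian is
$$\nabla t\,\nabla t^\top-\frac{\zeta t}{\|y\|}\Big(I-\frac{yy^\top}{\|y\|^2}\Big),$$
with eigenvalues in $[-\sqrt2\zeta,(\sqrt2+\zeta)^2]$. Every line splits into finitely many intervals on whose interiors either $t>0$ or $\varphi=0$, so these curvature bounds hold globally.

Each block occurs in at most two links. Therefore $f$ has strong convexity parameter at least $\mu-2\sqrt2\zeta\ge9/\kappa$ and smoothness parameter at most $\mu+2(\sqrt2+\zeta)^2\le9$. Since $f(0)\le1/2$, its minimizer satisfies $\|x^*\|\le\mu^{-1/2}$. Hence $g(x)=\frac\mu9f(x/\sqrt\mu)$ belongs to $\mathcal S_\kappa$.

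*Evaluation.* Let $J$ be the last visible block, with $J=0$ if there is none. Decoding gives $u_1,\dots,u_J$. If $J<T$, one call to $\mathsf{Solve}$ gives $u_{J+1}$. This determines all links $j\le J+1$. For $j\ge J+2$, both blocks of the link are hidden, so
$$|z_{j-1}-z_j|\le\sqrt2\gamma\,\|(x_{j-1},x_j)\|.$$
Such a link has zero value and zero gradient.

*Extraction.* The function $f$ is invariant under reflecting $x_j$ about the line spanned by $v_j$. Its unique minimizer therefore has $x_j^*=z_jv_j$. In the rest of the proof, $z_j$ and $t_j$ are evaluated at $x^*$. Set $t_{T+1}=0$ and $\chi=(1+\zeta)/(1-\zeta)$.

When $t_j$ or $t_{j+1}$ is positive, its derivative along $v_j$ in block $j$ has absolute value in $[1-\zeta,1+\zeta]$. Stationarity and the definition of $t_j$ give, respectively,
$$t_j\le\chi(\mu|z_j|+t_{j+1}),\qquad |z_{j-1}|\le\chi(|z_j|+t_j).$$
Thus $M_j=\sqrt\mu\,|z_j|+t_{j+1}$ satisfies
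$$M_{j-1}\le\chi^2(1+2\sqrt\mu)M_j\le e^{9/\sqrt\kappa}M_j,$$
where we used $\ln\chi\le3/\kappa$ and $\kappa\ge12$. Since $M_0\ge\sqrt\mu$ and $M_T=\sqrt\mu\,|z_T|$, we obtain $z_T^2\ge e^{-18T/\sqrt\kappa}\ge\sqrt\epsilon$.

Now suppose that $g(x)-g^*\le\epsilon$, and let $\bar x=x/\sqrt\mu$. Strong convexity and $\epsilon\le\kappa^{-4}$ give
$$\|\bar x-x^*\|^2\le\frac{\kappa^2\epsilon}{6}\le\frac{z_T^2}{4}.$$
It follows that $|\langle v_T,\bar x_T\rangle|\ge\|\bar x_T\|/3>0$. Block $T$ is therefore visible, and it contains all the solutions. ∎

## 3 Running-Time Lower Bounds

It remains to supply puzzles for which finding all $T$ solutions costs $T$ times as much as finding one.

### 3.1 Ideal Hash Functions: The Exact Constant

Let $H(i,\cdot):\{0,1\}^k\to\{0,1\}^k$ and $H'(j,\cdot):\{0,1\}^k\to\{0,1\}^{2k}$ be independent random functions, available to both the program and the algorithm. The algorithm receives the text of the program. It may make hash calls in parallel rounds, and all its other computation is free.

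**Theorem 3.1.** *For every $N$, $k$ and $\delta\in(0,1)$, there is $S_0=\mathrm{poly}(N,k,1/\delta)$ with the following property. For every integer $S\ge S_0$, there are a random $f\in\mathcal H_1$ and a random program $P$ such that:*

1. *With probability at least $1-(N+1)2^{-k}$, the program evaluates $f$ and $\nabla f$ at every rational point, to any precision, using at most $S$ hash calls.*
2. *Any algorithm that is given $P$ and makes at most $Q$ hash calls, in at most $(N+1-\delta)S$ rounds, outputs a point with*
$$f(x)-f^*>\frac{1-\delta}{2\theta_N^2},$$
*except with probability at most $(Q+S_0)2^{-k}$.*

For comparison, the Optimized Gradient Method reaches error $1/(2\theta_N^2)$, up to rounding, with $NS$ hash calls.

*Proof.* Let $T=N+1$, and let $Q_0\ge1$ bound the number of calls to $\mathsf{Test}$ in Theorem 2.6. Set $S_0=(T+3)Q_0/\delta$ and $W=S-Q_0$. Define
$$w_0=0^k,\qquad w_i=H(i,w_{i-1}),\qquad u_j=w_{jW}.$$
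The program stores the tags $H'(j,u_j)$. The procedure $\mathsf{Test}(j,u)$ compares $H'(j,u)$ with the $j$-th tag, and $\mathsf{Solve}$ follows the chain for $W$ steps. With probability at least $1-T2^{-k}$, no tag has a second preimage, and we have a puzzle system. Taking $P=\mathsf{Eval}$ proves the first claim.

We next show that an algorithm making $Q'$ calls in fewer than $TW$ rounds outputs $w_{TW}$ with probability at most $(Q'+1)2^{-k}$. Sample the $w_i$, the tags, and two families of random functions independently. Then overwrite the functions at $(i+1,w_i)$ and $(j,w_{jW})$ so that they agree with the chain and the tags. This produces the correct distribution.

Consider a modified experiment in which round $t$ uses only the overwritten entries associated with the arguments $w_0,\dots,w_{t-1}$. There, the calls in round $t$ are independent of $w_t,\dots,w_{TW}$. Each call specifies one index, so it hits an omitted entry with probability at most $2^{-k}$. If no call does, the two experiments agree. In the modified experiment the output is independent of $w_{TW}$, which proves the bound.

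Finally, follow the algorithm in the theorem by $\mathsf{Extract}$. Together they make at most $Q+Q_0$ calls, in at most $(T-\delta)S+Q_0<TW$ rounds. If the tags have unique preimages and the error is at most $(1-\delta)/(2\theta_N^2)$, they find $w_{TW}$. That error is therefore reached with probability at most $(Q+Q_0+1+T)2^{-k}\le(Q+S_0)2^{-k}$. ∎

### 3.2 The Standard Model: Equivalence with Circuit Iteration

We now remove the oracle altogether. Algorithms run on a randomized RAM and must succeed with probability at least $2/3$.

A *minimization instance* consists of the class parameters, $d$, $\epsilon$, a precision $p\ge c_0\log(2d/\epsilon)$, and a Boolean circuit $P$ of size $S$. Here $c_0$ is a sufficiently large constant. The coordinates of a point are represented as multiples of $2^{-p}$ of magnitude at most $2^p$. The circuit is promised to compute $f$ and $\nabla f$ to within $2^{-p}$ at all such points, for some $f$ in the class. The task is to output such a point with error at most $\epsilon$.

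An *iteration instance* consists of a circuit $\Psi:\{0,1\}^n\to\{0,1\}^n$ of size $s$, a string $y_0$, and an integer $T$. The task is to output $y_T$, where $y_j=\Psi(y_{j-1})$.

**Definition 3.2.** An exponent $\beta\in[0,1]$ is *achievable* for one of these problems if there is a constant $C$ such that, for every $\delta>0$, some algorithm solves it in time
$$O\big(S^{1+\delta}N^\beta+(dpN)^C\big)\ \text{ (minimization)},\qquad O\big(s^{1+\delta}T^\beta+(nT)^C\big)\ \text{ (iteration)}.$$

The constant $C$ must not depend on $\delta$. Accelerated methods and direct simulation achieve $\beta=1$.

**Assumption 3.3.** The following exist, with security parameter $\lambda$ and security against polynomial-size circuits.

1. *One-way permutations.*
2. *Laconic function evaluation with linear overhead.* For a circuit $F$ of size $s\le 2^\lambda$ with $\ell$ input and output bits, a randomized setup runs in time $s\cdot\mathrm{poly}(\lambda)+\mathrm{poly}(\ell,\lambda)$. It outputs a public key and a public circuit $\mathsf{Dec}$. Using the key, the randomized algorithm $\mathsf{Enc}$ runs in time $\mathrm{poly}(\ell,\lambda)$, and $\mathsf{Dec}(\mathsf{Enc}(w))=F(w)$ except with negligible probability. For any fixed polynomial-size $F$ and inputs with $F(w)=F(w')$, the encryptions of $w$ and $w'$ are indistinguishable, even given the output of the setup.

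Laconic function evaluation was introduced by Quach, Wee and Wichs [QWW18]. They construct it from learning with errors (LWE), with overhead that is also polynomial in the depth of $F$. Hsieh, Lin and Luo [HLL23] remove the dependence on depth under a circular-security form of LWE. Both constructions process $F$ gate by gate, which gives the circuit $\mathsf{Dec}$ above, and their simulation security implies the indistinguishability we use.

The first item has two textbook consequences.

- There is a pseudorandom generator $G=(G_0,G_1):\{0,1\}^\lambda\to\{0,1\}^{2\lambda}\times\{0,1\}^\lambda$ with $G_0$ injective [GL89].
- Circuits can be *garbled* [Yao86, LP09]. A garbled circuit has two $\lambda$-bit labels for each input bit, and it can be evaluated on $y$ from the labels selected by $y$. The garbled circuit and these labels can be simulated, up to computational indistinguishability, from the output and the size of the circuit.

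**Theorem 3.4.** *Suppose that Assumption 3.3 holds. Consider minimization over $\mathcal H_\nu$ for any fixed $\nu$, or over the classes $\mathcal S_\kappa$. An exponent is achievable for this problem if and only if it is achievable for iteration.*

*Proof.* An accelerated method is itself an iterated circuit. This gives one direction without any assumption, and the details are in Appendix B. For the other, suppose that $\beta$ is achievable for minimization, and fix $\delta\in(0,1]$.

Let $(\Psi,y_0,T)$ be an iteration instance. We may assume that $s\ge nT$, since otherwise direct simulation takes time $\mathrm{poly}(nT)$. Set $\lambda=\lceil s^\tau\rceil$, for a small constant $\tau>0$ chosen below. All the computations that follow then take time polynomial in $\lambda$.

*The reduction.* For a table $K=(K_{i,a})_{i\le n,\,a\in\{0,1\}}$ of $\lambda$-bit seeds, define
$$F(y,K)=\Big(\Psi(y),\ \big(K_{i,\Psi(y)_i}\big)_{i\le n}\Big).$$
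This circuit has size $s+O(n\lambda)$. Run the setup for $F$ once.

For each $j\le T$, choose a uniform table $K^j$. Garble the circuit $y\mapsto\mathsf{Enc}(y,K^j)$, with fresh coins hardwired, to obtain $\Gamma_j$ and labels $\Lambda^j_{i,a}$. Publish:

- the output of the setup and all the $\Gamma_j$;
- the labels of $\Gamma_1$ selected by $y_0$;
- the tags $G_0(K^j_{i,a})$, for all $j,i,a$;
- the masked labels $\Lambda^{j+1}_{i,a}\oplus G_1(K^j_{i,a})$, for all $j<T$ and all $i,a$.

The intended solutions are $u_j=F(y_{j-1},K^j)$. The circuit $\mathsf{Test}(j,\cdot)$ accepts $(y,r_1,\dots,r_n)$ if $G_0(r_i)$ equals the tag indexed by $(j,i,y_i)$ for every $i$. The circuit $\mathsf{Solve}(j,u_{j-1})$ uses the seeds in $u_{j-1}$ to unmask the labels of $y_{j-1}$, evaluates $\Gamma_j$, and applies $\mathsf{Dec}$. For $j=1$ it uses the published labels. It contains a single copy of $\mathsf{Dec}$.

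Choose the parameters in Theorem 2.7 or 2.8 so that $T$ puzzles are encoded and $N=O(T)$, and take the smallest allowed $p$. Compile $\mathsf{Eval}$ into a circuit $P$ containing one copy of $\mathsf{Solve}$. Run the minimization algorithm on $P$, stopping it at its time bound. Apply $\mathsf{Extract}$, and output the first component of the last solution.

*Correctness.* As constructed, $\mathsf{Test}$ accepts many strings, so $P$ need not satisfy the promise. We show that it is indistinguishable from a circuit that does.

Call the seed $K^j_{i,a}$ and the label $\Lambda^{j+1}_{i,a}$ *active* if $a=(y_j)_i$. For $j=1,\dots,T$ in order, make three changes to the published data.

1. Replace $\Gamma_j$ and its active labels by their simulation from the output $\mathsf{Enc}(y_{j-1},K^j)$. This is permitted because the inactive labels of $\Gamma_j$ are not used anywhere at this stage.
2. In this encryption, replace the inactive seeds of $K^j$ by zeros. The value of $F$ is unchanged, so the security of $\mathsf{Enc}$ applies. All other encryptions can be generated from the public key.
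3. The inactive seeds of $K^j$ now occur only through their images under $G$. Replace these images by uniform strings. The masked inactive labels of $\Gamma_{j+1}$ become uniform and independent of the labels, as the next application of step 1 requires.

There are polynomially many changes, each indistinguishable. Hence the final distribution is indistinguishable from the real one.

In the final distribution, all inactive tags lie outside the range of $G_0$, except with probability $nT2^{-\lambda}$. Since $G_0$ is injective, $\mathsf{Test}(j,\cdot)$ then accepts at most one string, and its first component is $y_j$.

Now consider the event that successive calls to $\mathsf{Solve}$ produce strings that pass all $T$ tests. It can be checked efficiently from the published data, and it fails with negligible probability in the real distribution. The same is therefore true in the final distribution.

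Thus the final data form a puzzle system except with negligible probability, and on them the reduction outputs $y_T$ with probability at least $2/3-o(1)$. This event can also be checked in time polynomial in $\lambda$, so the same bound holds in the real distribution. Repeating a constant number of times and taking the majority restores success probability $2/3$.

*Running time.* There is a constant $C_1$, independent of $\delta$ and $\tau$, such that $S$ and the time to build $P$ are at most $s\lambda^{C_1}+(nT\lambda)^{C_1}$. Enlarging $C_1$, both $(dpN)^C$ and the time of $\mathsf{Extract}$ are at most $(nT\lambda)^{C_1}$.

Take $\tau=\delta/(2C_1)$. Since $(nT\lambda)^{C_1}\le(nT)^{2C_1}+\lambda^{2C_1}$, the total time is
$$O\big(s^{(1+\delta)^2}T^\beta+(nT)^{4C_1+1}\big).$$
As $\delta$ was arbitrary, $\beta$ is achievable for iteration. ∎

In the strongly convex case, the reduction may use either fixed $\kappa$ or $\epsilon=\kappa^{-4}$. The lower bound thus applies separately to the factors $\ln(1/\epsilon)$ and $\sqrt\kappa$.

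**Corollary 3.5.** *Suppose that Assumption 3.3 holds and that some $\beta<1$ is achievable for one of these minimization problems. Then there is $c>0$ such that satisfiability of circuits with $m$ inputs and size $\ell$ can be decided in randomized time $2^{(1-c)m}\mathrm{poly}(\ell)$.*

*Proof.* By Theorem 3.4, $\beta$ is achievable for iteration, with some constant $C\ge1$. Let $T=2^{\lfloor m/(2C)\rfloor}$. The state of $\Psi$ consists of a flag and an assignment to the first $\log_2T$ variables. In one step, $\Psi$ tries all completions, sets the flag if one is satisfying, and increments the assignment. Its size is $O(\ell2^m/T)$, and $T$ iterations decide satisfiability. With $\delta=(1-\beta)/(4C)$, the time is
$$\mathrm{poly}(\ell)\big(2^{(1+\delta)m}T^{\beta-1}+2^{m/2}\big)\le2^{(1-\delta)m}\,\mathrm{poly}(\ell).\qquad∎$$

We do not rely on the Exponential Time Hypothesis, whose refutation was recently announced. An algorithm as in Corollary 3.5 is reported to remain unknown even for CNF formulas of unbounded width [MIT26].

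## 4 Conclusion

We have shown that the black-box optimality of acceleration carries over to algorithms that read the objective's code. With an ideal hash function, even the exact constant is preserved. In the standard model, under Assumption 3.3, improving the exponent for convex minimization is exactly as hard as improving it for arbitrary iterated computation. The hardness of iteration cannot be dropped as a hypothesis, since by Appendix B any speedup for iteration also speeds up acceleration.

Several questions remain. Our instances have $d\gg N$, so they leave open whether cutting-plane methods are optimal in running time in low dimension. Our gradient programs also branch on the query, so the argument does not cover quadratics given by a linear circuit. Finally, it would be interesting to know whether Theorem 3.4 holds with only one-way functions.

## A Properties of the Code

*Proof of Proposition 1.3.* Let $q$ be the smallest prime with $q\ge256k/\gamma^6$. Identify $u$ with the polynomial $\pi_u\in\mathbb F_q[X]$ of degree less than $k$ whose coefficients are the bits of $u$. With $m=q^2$, set
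$$E(u)=\frac1{\sqrt q}\sum_{a\in\mathbb F_q}e_{(a,\pi_u(a))}.$$

If $y=0$, the list is empty. Otherwise, call a coordinate of $y$ *heavy* if its magnitude is at least $\gamma\|y\|/(2\sqrt q)$. There are at most $4q/\gamma^2$ heavy coordinates. If the graph of $\pi_u$ contains $t$ of them, the Cauchy–Schwarz inequality gives
$$|\langle E(u),y\rangle|\le\big(\gamma/2+\sqrt{t/q}\big)\|y\|.$$
Every $u$ that must be listed therefore has $t>\gamma^2q/4$.

By linear algebra, find a nonzero polynomial $A(X,Y)$ that vanishes at all heavy coordinates and has
$$\deg_XA\le\gamma^2q/8,\qquad\deg_YA\le32/\gamma^4.$$
It exists because there are more than $4q/\gamma^2$ available monomials. The polynomial $A(X,\pi_u(X))$ has degree at most $\gamma^2q/8+32k/\gamma^4\le\gamma^2q/4$. For each required $u$ it has more roots than this, so it vanishes identically, and $Y-\pi_u(X)$ divides $A$.

There are at most $32/\gamma^4$ such factors, and they can be found deterministically in time $\mathrm{poly}(q)$ [RR00]. We keep those that have binary coefficients and satisfy the required inequality. After squaring, all comparisons are between rationals and can be made exactly. ∎

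## B Omitted Proofs from Section 3

*Remaining direction of Theorem 3.4.* We use the following result of [DGN14]. Let $X$ be a ball of radius $r$ containing a minimizer. Suppose that each query $y\in X$ returns a vector $g$ such that, for some real $a$,
$$0\le f(x)-a-\langle g,x-y\rangle\le\frac L2\|x-y\|^2+\Delta\qquad\text{for all }x\in X.$$
Then $K$ steps of the fast gradient method give error $O(Lr^2/K^2+K\Delta)$. The method uses only the vectors $g$, linear combinations, and projections onto $X$.

Answer a query $y$ by running $P$ at a representable point $\tilde y$ within distance $\eta=O(\sqrt d\,2^{-p})$ of $y$. The answer $g$ is within $\eta$ of $\nabla f(\tilde y)$. For $f\in\mathcal H_\nu$ and $r\le1$, the choice $a=f(\tilde y)+\langle\nabla f(\tilde y),y-\tilde y\rangle-2\eta$ gives
$$0\le f(x)-a-\langle g,x-y\rangle\le\|x-y\|^{1+\nu}+O(\eta).$$
For any $\Delta_0>0$ and $t\ge0$,
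$$t^{1+\nu}\le\Delta_0+\Delta_0^{-(1-\nu)/(1+\nu)}\,t^2.$$
Take $\Delta_0$ to be a small constant multiple of $\epsilon/K$. The error is then at most $\epsilon/2$ for some $K=O(N)$, provided that $c_0$ is large enough.

For $f\in\mathcal S_\kappa$, use $L=2$ and $\Delta=O(\eta)$. As long as $r^2\ge\epsilon$, a run of $O(\sqrt\kappa)$ steps returns a point within $r/2$ of the minimizer. Restarting $O(\ln(1/\epsilon))$ times again gives error at most $\epsilon/2$ after $O(N)$ queries. In both cases, rounding the output adds at most $\epsilon/2$ to the error.

Each query, and the output, can be computed to the required precision from the previous answers in time $\mathrm{poly}(d,p,N)$. Let the state consist of a counter and the list of these answers. One step of the method is then a circuit of size $S+\mathrm{poly}(d,p,N)$ acting on $\mathrm{poly}(d,p,N)$ bits. Applying an iteration algorithm with exponent $\beta$ to $O(N)$ steps of this circuit achieves exponent $\beta$ for minimization. ∎
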